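\documentclass[reqno]{amsart}
\usepackage{amssymb,latexsym}

\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\II}{\mathrm{II}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity and Almost Sure Energy Growth]
{Rigidity and Almost Sure Energy Growth in Discrete Lagrangian Mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 65P10, 37D30; Secondary 37J40}
\keywords{Variational integrator, Ge--Marsden theorem, Anosov flow, accessibility}

\begin{abstract}
We study the energy of Lebesgue almost every trajectory of a symplectic
integrator, over unlimited times, when the energy levels of the
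mechanical system are Anosov. The first result extends the theorem of Ge
and Marsden from exact to approximate conservation: if the energy error
stays small forever on a set of positive measure, then the integrator has
an invariant $C^1$ hypersurface, on which it is a reparametrized
Hamiltonian flow. The second concerns the Moser--Veselov (SHAKE)
discretization of a free particle on a surface with Anosov geodesic flow.
For almost every analytic embedding and every step size $h$, almost every
numerical trajectory reaches an energy of order $h^{-2}$. All but an
exponentially small fraction of the trajectories multiply their energy by
any given factor within $e^{C/h}$ steps.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent {\bf Background.} Marsden, Pekarsky, and Shkoller \cite{MPeS}
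showed that an invariant discrete Lagrangian on a Lie group determines a
Poisson structure whose symplectic leaves confine the reduced numerical
trajectories for all time. A true trajectory is confined further, to one
energy level in its leaf. How much of this second confinement survives
discretization is a basic question about structure-preserving integrators.

Three answers are classical. Ge and Marsden \cite{GM} observed that, for a
system with no other integrals, a symplectic algorithm which conserves
energy \emph{exactly} is the true flow up to a change of time. Backward
error analysis shows that an analytic symplectic algorithm with step $h$
conserves energy \emph{approximately} for $e^{c/h}$ steps \cite{BG,HLW}.
For nondegenerate integrable systems, KAM theory extends approximate
conservation to all time on a set of positive measure \cite{Sh}. None of
these says whether a typical numerical trajectory of a chaotic system
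stays near its energy level forever.
\medskip

\noindent {\bf Main Results of this Paper.} We treat this question for
uniformly hyperbolic systems. Theorem \ref{rigid} applies to every
symplectic integrator, in any number of degrees of freedom. If a set of
trajectories of positive measure stays forever in a band around an Anosov
level, then the integrator has an exactly invariant hypersurface, and it
moves the points of that hypersurface along its characteristics. Thus the
conclusion of Ge and Marsden holds on a modified energy level, under the
sole assumption that the energy error stays small. In particular, if
\emph{one} trajectory crosses the band, then \emph{almost every}
trajectory leaves it.

Theorem \ref{growth} decides what happens for a standard algorithm. We
discretize a free particle on a surface in Euclidean space by the squared
chord length. This is the construction of Moser and Veselov \cite{MoV},
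and it is the SHAKE algorithm of molecular dynamics. If the geodesic flow
is Anosov, then for almost every analytic embedding the energy of almost
every numerical trajectory grows until a single step has macroscopic
length. Reducing $h$ delays this but does not prevent it. The time that a
typical trajectory needs to double its energy lies between $e^{c/h}$ and
$e^{C/h}$.
\medskip

\noindent {\bf Relation to Earlier Work.} The drift is a form of Arnold
diffusion \cite{A}. Results on that subject usually construct special
orbits, as in \cite{GT,Du}, or stochastic behavior on special invariant
sets, as in \cite{GKMR}. Dolgopyat and Liverani \cite{DL} obtained energy
diffusion for typical orbits of weakly coupled geodesic flows. There the
effect appears at a finite order in the coupling, whereas here it vanishes
to all orders in $h$.

Our tools come from partial hyperbolicity. The first step in the proof of
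Theorem \ref{rigid} is Hopf's argument, in a form due to Zhang \cite{Z}.
Smoothness is then deduced from homogeneity, as in \cite{RHV}. For a fixed
map, accessibility gives ergodicity without a rate \cite{BW}; for its
genericity when the center has dimension two, see \cite{HS}. Theorem
\ref{growth} needs two further ingredients. One is a lower bound on
accessibility, for all small $h$, within the family of SHAKE maps; it uses
the path functionals of Katok and Kononenko \cite{KK}. The other is a
version of Hopf's argument with polynomial losses. This was suggested by
the forward and backward martingales of Lyons and Zheng \cite{LZ} and by
the decay of oscillation in elliptic regularity theory \cite{Mo}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integrators and partial hyperbolicity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $H$ be a smooth Hamiltonian on a symplectic manifold $(P,\omega)$,
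with flow $\varphi_t$. A {\bfi band} is a compact set
$\{E_-\le H\le E_+\}$ consisting of connected regular levels.

\begin{defn}
A {\bfi symplectic integrator} is a family of symplectic maps $\Phi_h$,
defined near a band, with $\Phi_h=\varphi_h+O(h^2)$ in every $C^r$ norm.
We require it to be exact: in a Weinstein neighborhood of the diagonal,
the graph of $\varphi_{-h}\circ\Phi_h$ is the graph of an exact form
$dS_h$.
\end{defn}

Exactness holds for the algorithm defined by a discrete Lagrangian on
$Q\times Q$. It also holds whenever $\Phi_h$ is defined on all of a
compact, simply connected $P$.

\subsection{Closing up an energy band}\label{closing}

Suppose that the flow is Anosov on each level of a band. Identify a
neighborhood of the band with the product of a level $\Sigma$ and an
interval, and write $(w,v)$ for its points, where $v$ is a function of
$H$. Normalize $S_h$ to be $O(h^2)$ and multiply it by a cutoff function.
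This gives a symplectic map equal to $\Phi_h$ on the band and to
$\varphi_h$ outside a slightly larger band. Now complete the interval to a
circle. The added slices carry the flows and Liouville measures of the
same levels, traversed smoothly in reverse order.

We obtain a volume preserving diffeomorphism of the closed manifold
$\Sigma\times S^1$, still written $\Phi_h$, which agrees with the
integrator on the band. Fix a large $T$ and put
$$
F=\Phi_h^m,\qquad m=\lceil T/h\rceil .
$$
As $h\to0$, the map $F$ converges in $C^2$ to the time $T$ map of a flow
which is Anosov on each slice.

\subsection{Invariant foliations}

We use the following standard facts.
\smallskip

\noindent {\bf (P1)} \cite{BP,PS} For small $h$, the map $F$ is partially
hyperbolic, with a H\"older splitting $E^s\oplus E^c\oplus E^u$ and
$\dim E^c=2$. The bundles $E^s$ and $E^u$ are tangent to absolutely
continuous invariant foliations. All constants are uniform in $h$. Suppose
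that $E^u$ is spanned by a H\"older vector field $X$, with
$DF\cdot X=J\,X\circ F$. By the formula for the conditional densities of
volume, the flow $\Psi_t$ of $X$ along the leaves has Jacobian
\begin{equation}\label{jac}
\Jac\Psi_t(z)=\prod_{j\ge1}\frac{J(F^{-j}z)}{J(F^{-j}\Psi_tz)} .
\end{equation}
The same holds for $E^s$, with $F^{-1}$ in place of $F$.
\smallskip

An {\bfi $su$-path} is a finite chain of arcs, called legs, each of which
lies in a stable or an unstable leaf. The ends of the legs are its
{\bfi corners}.
\smallskip

\noindent {\bf (P2)} \cite{HPS,PSW} Suppose that $F$ is sufficiently
$C^2$-close to $\varphi_T|_\Sigma\times\mathrm{id}$. Then it has invariant
center, center-stable and center-unstable foliations. A homeomorphism near
the identity matches their leaves with those of the product, and matched
leaves are $C^1$-close. Two points whose full orbits stay close lie in one
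center plaque. The stable and unstable holonomies between center plaques
are $C^1$. Their derivatives are uniform limits of products of the maps
$DF^{\pm1}|_{E^c}$, and so depend continuously on the plaques and on $F$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant hypersurfaces and the Ge--Marsden theorem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The {\bfi characteristics} of a hypersurface in $P$ are the curves in it
which are tangent to the kernel of the restriction of $\omega$. They are
the trajectories of any Hamiltonian that has the hypersurface as a regular
level.

\begin{thm}\label{rigid}
Let $\Sigma=H^{-1}(E)$ be a compact, connected, regular level. Assume that
the flow on $\Sigma$ is Anosov and that its strong stable and unstable
foliations are not jointly integrable. Let $\varepsilon>0$ be sufficiently
small and let $B$ be the band $|H-E|\le\varepsilon$ around $\Sigma$. For
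every symplectic integrator and every sufficiently small $h$, at least one
of the following holds.
\begin{itemize}
\item[(a)] Almost every point of $B$ leaves $B$ under iteration of
$\Phi_h$.
\item[(b)] The band $B$ contains a $\Phi_h$-invariant $C^1$ hypersurface
$\Sigma'$, which is a graph over $\Sigma$, and $\Phi_h$ moves each point
of $\Sigma'$ along its own characteristic.
\end{itemize}
The $C^1$ distance from $\Sigma'$ to a level of $H$ tends to zero with $h$.
\end{thm}

The hypothesis is open in $H$. It holds for every Anosov geodesic flow,
since the strong bundles span a contact distribution. Hence it holds at
high energy for every potential on a closed manifold of negative
curvature.

\begin{proof}
Put $v=(H-E)/\varepsilon$ and close up the band $|v|\le2$. Taking
$\varepsilon$ small, and then $h$ small, makes $F$ as close as we wish to
$\varphi_T|_\Sigma\times\mathrm{id}$ in $C^2$. Assume that (a) fails. Since
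volume is preserved, the points whose full orbits stay in $B$ form a set
of positive measure. Let $K\subset B$ be the support of the restriction of
volume to this set. It is compact and invariant.

\emph{Step 1: $K$ is a union of stable leaves and a union of unstable
leaves.} Let $\chi=\dist(\cdot,K)$. The set $Z$ on which the forward
Birkhoff averages of $\chi$ tend to zero is a union of stable leaves, and
it contains $K$. By the ergodic theorem $\int_Z\chi=0$, so $Z\setminus K$
is null. Let $y$ lie on the stable leaf of $z\in K$. Every neighborhood of
$z$ meets $K$ in positive measure. By absolute continuity, every
neighborhood of $y$ meets $Z$, and hence $K$, in positive measure. Thus
$y\in K$. Unstable leaves are treated in the same way.

\emph{Step 2: the upper boundary of $K$ in a center plaque.} Consider
first the flow on $\Sigma$. Since its strong foliations are not jointly
integrable, some small $su$-quadrilateral ends on the local orbit of its
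initial point, at a nonzero time. As we shrink the quadrilateral, its
endpoint sweeps out an orbit segment. Moreover, any two points of $\Sigma$
are joined by an $su$-path \cite{BPW}, and by compactness the number and
lengths of the legs can be bounded. Combining these facts gives
$\tau_0>0$ with the following property. For all $w,w'\in\Sigma$ there is a
continuous family of bounded $su$-paths from $w$ whose endpoints sweep out
$\varphi_{[-2\tau_0,2\tau_0]}(w')$.

Let $z_*=(w_*,v_*)$ maximize $v$ on $K$. Let $\mathcal C$ be any center
plaque of $F$, with coordinates $(\tau,v)$ close to orbit time and height,
where $|v|\le2$. By (P2), the family of paths just described gives a
continuous family of holonomies $\mathfrak h_t$ from the plaque of $z_*$
to $\mathcal C$. They are $C^1$-close to translations in $\tau$. The
$\tau$-coordinate of $\mathfrak h_tz_*$ covers $[-\tau_0,\tau_0]$.

Holonomies preserve $K$ and its complement, and there is no point of $K$
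above the line $v=v_*$. Hence through each point $\mathfrak h_tz_*\in K$
there passes a graph of small slope with no point of $K$ above it. It
follows that the chord between any two of these points has small slope.
They therefore form a Lipschitz graph over $[-\tau_0,\tau_0]$, and this
graph is the upper boundary of $K$ there. We call it the \emph{top curve}
of $\mathcal C$.

\emph{Step 3: smoothness.} Bounded holonomies take top curves locally to
top curves, and every point of a top curve is an image of $z_*$. A
Lipschitz function is differentiable somewhere, so the top curves are
differentiable everywhere. A derivative has a point of continuity, so they
are $C^1$. By (P2), their tangent lines $\mathcal L$ also vary
continuously from plaque to plaque.

Let $\Sigma'$ be the union of the top curves. Locally it is obtained from
one top curve by applying all short stable holonomies and then all short
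unstable ones. It is therefore a closed topological hypersurface. Two
nearby points of $\Sigma'$ are joined in $\Sigma'$ by a stable arc, an
unstable arc and an arc of a top curve, of total length comparable to
their distance. Thus short chords are asymptotically tangent to the
continuous hyperplane field $E^s\oplus\mathcal L\oplus E^u$, and $\Sigma'$
is $C^1$. It is nearly horizontal and meets each plaque in one curve, so
it is a graph over $\Sigma$. As $h\to0$, the strong bundles and the
holonomies converge to those of the exact flow, which preserves $v$. This
proves the last assertion of the theorem.

\emph{Step 4: the motion on $\Sigma'$.} The map $\Phi_h$ commutes with
$F$, so the $F$-orbits of $z$ and $\Phi_hz$ stay $O(h)$ apart. By (P2)
these two points lie in one center plaque. Since $\Phi_h$ preserves $K$
and is $C^1$-close to the identity, it moves each top curve along itself.
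Along orbits in $K$ the map $F$ is symplectic, and a comparison of growth
rates shows that $E^c$ is $\omega$-orthogonal to $E^s\oplus E^u$. Hence
$\mathcal L$ is the kernel of $\omega$ on $T\Sigma'$, and the top curves
are characteristics.
\end{proof}

\begin{cor}
In the setting of Theorem \ref{rigid}, suppose that one numerical
trajectory passes through $B$ from one side to the other. Then almost
every trajectory starting in $B$ leaves $B$.
\end{cor}

\begin{proof}
In case (b), the map $\Phi_h$ preserves each side of $\Sigma'$.
\end{proof}

\begin{rem}
{\rm The Legendre transform of \cite{MPeS} conjugates the discrete
Euler-Poincar\'e algorithm on a symplectic leaf in $G$ to a symplectic map
of a coadjoint orbit. For compact connected $G$ the orbits are simply
connected, so Theorem \ref{rigid} applies leaf by leaf. Its hypothesis is
met by suitable polynomial Hamiltonians on every four-dimensional orbit,
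for instance in $\mathfrak{so}(4)^*$. Indeed, a Darboux ball contains a
closed Lagrangian surface of negative Euler characteristic \cite{Gi}, and
near this surface one can approximate the kinetic energy of a hyperbolic
metric.}
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Energy growth for a particle on a surface}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent {\bf The Basic Set Up.} Let $\iota:M\to\mathbb R^d$ be an
analytic embedding of a closed, connected, oriented surface, and let
$H=\frac12|p|^2$ for the induced metric. The discrete Lagrangian
$$
\mathbb L(q,q')=\frac1{2h}\,|\iota(q')-\iota(q)|^2
$$
has the discrete Euler-Lagrange equations
\begin{equation}\label{shake}
d\iota(q_k)^T\bigl(\iota(q_{k+1})-2\iota(q_k)+\iota(q_{k-1})\bigr)=0 .
\end{equation}
With $p_k=D_2\mathbb L(q_{k-1},q_k)$, they define a symplectic integrator
$\Phi_h=\varphi_h+O(h^3)$ wherever $h|p|$ is small. This is the SHAKE, or
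RATTLE, algorithm \cite{HLW}. The rigid body Lagrangian
$\operatorname{Tr}(f\Lambda)$ of \cite{MoV,MPeS} arises in the same way
from the matrix embedding of $\operatorname{SO}(3)$. Note that
$p\mapsto hp$ conjugates $\Phi_h$ to $\Phi_1$.

Fix an analytic embedding $\iota_0$ whose geodesic flow is Anosov, scaled
so that $\iota_0(M)\subset(-1,1)^d$. Examples are given by surfaces of
negative curvature, by certain surfaces in $\mathbb R^3$ \cite{DP}, and by
the triple linkage \cite{HM}. Fix $\sigma>0$ and a sufficiently small
$\varepsilon>0$, and put
$$
\iota_a=\iota_0+\varepsilon\sum_{\nu\in\mathbb Z^d}e^{-\sigma|\nu|}
\bigl(\cos(\nu\cdot\iota_0)+\sin(\nu\cdot\iota_0)\bigr)\,a_\nu ,
$$
where the $a_\nu$ are independent and uniformly distributed in $[-1,1]^d$.
Each $\iota_a$ is an analytic embedding with Anosov geodesic flow.

\begin{thm}\label{growth}
For almost every $a$, the algorithm {\rm(\ref{shake})} for $\iota_a$ has
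the following properties.
\begin{itemize}
\item[(i)] There is $s_0>0$ such that, for every $h>0$, almost every
initial condition with $H\le s_0^2/2h^2$ has an iterate with
$H>s_0^2/2h^2$.
\item[(ii)] For every $\Lambda>1$ there are $C,h_0>0$ such that the
following holds for $0<h\le h_0$. The initial conditions with
$\Lambda^{-1}\le|p|\le\Lambda$ whose first $e^{C/h}$ iterates all satisfy
$|p|\le\Lambda$ form a set of volume at most $e^{-1/h}$.
\end{itemize}
\end{thm}

We use backward error analysis in the following form (see \cite{BG},
\cite[Chapter IX]{HLW}, and \cite{Ha} for the global modified
Hamiltonian). On each band there are $c_0>0$ and functions $\widetilde H$
such that, for small $h$ and uniformly in $a$,
\begin{equation}\label{bea}
\|\widetilde H-H\|_{C^3}\le Ch^2,\qquad
\|\widetilde H\circ\Phi_h-\widetilde H\|_{C^2}\le e^{-5c_0/h}.
\end{equation}
The bounds on derivatives follow by Cauchy's estimate from bounds on a
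complex neighborhood. In particular no trajectory doubles its energy in
fewer than $e^{c/h}$ steps, so the time in (ii) is optimal apart from the
constant.

The proof occupies the rest of this section. We show that $su$-paths of
bounded length fill balls of radius $e^{-C/h}$. We then show that this
forces an almost invariant function to have almost constant local
averages.

\subsection{Horocyclic paths}

Fix $a$. Let $S$ be the unit cotangent bundle, $g_t$ the geodesic flow and
$G$ its generator. The strong unstable and stable bundles are the
intersections of the weak ones with the contact planes, so they are
$C^{1+\alpha}$ for all $\alpha<1$ \cite{HK}. The fibers of $S\to M$ are
transverse to both weak bundles \cite{Kl}. Since $M$ is oriented, the
strong bundles are spanned by vector fields $U$ and $V$, which we
normalize to span unit symplectic area. Then
$$
Dg_t\cdot U=\lambda_t\,U\circ g_t,\qquad
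Dg_t\cdot V=\lambda_t^{-1}\,V\circ g_t,
$$
and $\lambda_t\ge4$ for all large $t$.

A {\bfi word} is a finite list of signed times for which one follows $U$
and $V$ alternately. It is {\bfi regular} at $w$ if three of these times
are local coordinates for the endpoint of the path from $w$. A geodesic
$\gamma$ {\bfi avoids} a point $q$ if, for some $c>0$,
\begin{equation}\label{avoid}
\dist(\gamma(t),q)\ge c\,(1+|t|)^{-2}\quad\text{for all }t .
\end{equation}
It {\bfi escapes from} $q$ if $\gamma(0)=q$ and (\ref{avoid}) holds for
$|t|\ge t_0$, where $t_0$ is half the injectivity radius. We write $\II$
for the second fundamental form.

\begin{lemma}\label{paths}
{\rm(a)} Any two points of $S$ are joined by a regular word, with uniform
bounds on the word and on its regularity.

{\rm(b)} There are points $w_\pm\in S$ and a ball $O\subset S$ with the
following properties. For $w\in O$ and $w'$ near $w_+$, there is a regular
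word from $w_-$ to $w$ ending with a $U$-leg, and one from $w$ to $w'$
beginning with a $V$-leg. In each word only three times vary, as $C^1$
functions of the endpoints. There are $w_0,w_1,w_2\in O$, with base points
$x_0,x_1,x_2$, such that for $l=1,2$:
\begin{itemize}
\item $\II(w_l,w_l)\neq0$, and the geodesic of $w_l$ escapes from $x_l$;
\item the geodesic of every other corner of the three paths
$w_-\to w_i\to w_+$ avoids $x_l$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Among the words starting at $w$, take one at which the endpoint map
has maximal rank. Nearby endpoints form a $C^1$ submanifold. Both $U$ and
$V$ are tangent to it, since otherwise one more leg would raise the rank.
By Stokes' theorem no $C^1$ surface is tangent to the contact planes, so
the rank is three. Hence the set reachable from any point is open, and it
equals $S$ by connectedness. A word containing a regular word is regular.
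Compactness gives the uniform bounds.

(b) Take two regular words $\mathbf t^-$ and $\mathbf t^+$ issuing from a
point $w$, beginning with a $U$-leg and a $V$-leg respectively. Let
$(w,\mathbf t^-,\mathbf t^+)$ vary in a small open set. For any $q\in M$,
the orbits which come within $k^{-2}$ of $q$ at a time $|t|\in[k,k+1]$
have Liouville measure $O(k^{-2})$. So almost every orbit avoids $q$.

Fix the base point $x$ of $w$. Each corner other than $w$, regarded as a
point of the two-dimensional local orbit space, depends submersively on
the remaining parameters. To see this, suppose that the last leg before it
is a $U$-leg. Its time moves the corner along $U$. The preceding
parameter, which is a time or the direction of $w$, moves it transversally
to the weak unstable foliation, because the flow of $U$ preserves that
foliation. Hence, for almost all parameters, these corners avoid both $q$
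and $x$.

For $w$ itself, cut the circle of radius $k$ about $x$ in the universal
cover into arcs of length about one. During the next unit of time, a
fraction $O(k^{-2})$ of each arc comes within $k^{-2}$ of a lift of $x$.
By bounded distortion the same bound holds for the initial directions.
Also, only countably many directions give geodesic loops. So almost every
direction escapes from $x$. By analyticity, $\II(w,w)\ne0$ almost
everywhere.

Finally, use as coordinates the point $w$, the two endpoints, and the
remaining times. By Fubini's theorem we may fix the endpoints $w_\pm$ and
the remaining times so that almost every triple $(w_0,w_1,w_2)$ has the
stated properties. Then reverse the word $\mathbf t^-$.
\end{proof}

\subsection{The invariant line fields of the algorithm}\label{fields}

Fix $\Lambda\ge2$ and an integer $N$. Let $\mathcal A_N$ be the set of $a$
for which the $C^{1+3/4}$ norms of $U$ and $V$, and all constants in Lemma
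\ref{paths}, are bounded by $N$, with the small constants bounded below by
$1/N$. Every $a$ belongs to some $\mathcal A_N$. From now on \emph{the
band} is $(2\Lambda)^{-1}\le|p|\le2\Lambda$, and estimates on it are
understood to hold on a slightly larger band as well.

Two further constants, a large $R$ and a small $\eta$, will be chosen at
the end. We close up the region $\eta/2\le|p|\le8\Lambda$ as in Section
\ref{closing}, and put
$$
\mu=e^{c_0/h},\qquad \rho=e^{-R/h}.
$$
Multiplicative constants and the required smallness of $h$ may depend on
$R$ and $\eta$. The exponents $c_0,C_1,\gamma,\kappa$ will not.

Partition the parameter space into finitely many {\bfi boxes} by dividing
each coordinate with $|\nu|\le L'/h$ into equal intervals of length about
$e^{-7c_0/h}$. If $L'$ is large, the embeddings in one box differ by at
most $e^{-6c_0/h}$ in $C^5$. Keep only the boxes that meet $\mathcal A_N$,
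and choose in each a reference parameter from $\mathcal A_N$.

We use the same coordinates for all parameters in a box. A state
$(q_{k-1},q_k)$ is sent to $T^*M$ by the reference Legendre transform, and
then to
$$
(w,v)\in S\times\mathbb R,\qquad w=(q,p/|p|),\quad
v=\tfrac12\mu\log(2\widetilde H),
$$
where $S$ and $\widetilde H$ belong to the reference parameter. Distances
and balls refer to these magnified coordinates unless we say otherwise. By
(\ref{bea}),
\begin{equation}\label{esmall}
\|v\circ\Phi_h-v\|_{C^2}\le\mu^{-3}
\end{equation}
on the band, for every parameter in the box. Consequently, on each region
$|v-v_0|\le1$, the map $F$ is $O(h^2)$-close in $C^2$ to a product
$g_\tau\times\mathrm{id}$. We take $T$ so large that $\lambda_\tau\ge4$.

Write the generator of $E^u$ as $X^u=U+Y$, where $Y$ is a combination of
$V$, $G$ and $\partial_v$. Then $|Y|\le1$. For the $v$-component this
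follows by summing the derivative of $v\circ\Phi_h-v$ along the
contracting backward images of $X^u$, which remain in the larger band for
an exponentially long time. Define $X^s$ in the same way, with $V$ in
place of $U$.

In general these fields are only H\"older. The next lemma shows that they
behave like $C^1$ fields at all scales above $\rho$. It allows several
vertical variables.

\begin{lemma}\label{lip}
Let $F,F'$ be defined on $S\times\{|v-v_0|\le1\}\subset S\times\mathbb R^k$.
Assume that both are $O(h^2)$-close to $g_\tau\times\mathrm{id}$ in $C^2$,
and that their $C^1$ distance is at most $A$. Let $U+Y$ and $U+Y'$ span
line fields invariant under $F$ and $F'$, with $|Y|,|Y'|\le1$. Then, on
$|v-v_0|\le\frac12$, we have $|Y|\le Ch^2$ and
$$
|Y(z)-Y'(z')|\le Ch^{1/2}\bigl(\dist(z,z')+\rho\bigr)+CA .
$$
\end{lemma}

\begin{proof}
Use the metric in which the frame $U,V,G,\partial_v$ is orthonormal, and
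write $\lambda=\lambda_\tau$. Invariance means that
$Y(Fz)=\Gamma_z(Y(z))$, where
$$
\Gamma_z(Y)=\lambda(z)^{-1}\operatorname{diag}(\lambda(z)^{-1},1,\dots,1)\,Y
+\text{error}.
$$
The error is $O(h^2)$. It is $O(h^{3/2})$ in $C^1$, because the frame is
$C^{1+3/4}$. Orbits of length $O(1/h)$ change $v$ by $O(h)$, so they stay
in the region. Iterating $\Gamma$ gives $|Y|,|Y'|\le Ch^2$.

Let $z_j=F^{-j}z$, $z'_j=F'^{-j}z'$, $d_j=\dist(z_j,z_j')$ and
$y_j=|Y(z_j)-Y'(z'_j)|$. Then
\begin{align*}
d_j&\le\lambda(z_j)(1+Ch^{3/2}+Cd_{j-1})\,d_{j-1}+CA,\\
y_{j-1}&\le\lambda(z_j)^{-1}(1+Ch^{3/2})\,y_j+Ch^{3/2}d_j+CA .
\end{align*}
Put $\Pi_j=\lambda(z_1)\cdots\lambda(z_j)\ge4^j$. Let $n$ be the last
index with $\Pi_n(d_0+A+\rho)\le c$, where $c$ is small; if there is none,
the assertion is trivial. Then $n\le R/h$, so the factors $1+Ch^{3/2}$
have a bounded product. Induction gives
\begin{equation}\label{sep}
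d_j\le C\,\Pi_j\,(d_0+A),\qquad j\le n .
\end{equation}
Hence $y_0\le Ch^2/\Pi_n+Ch^{3/2}n(d_0+A)+CA$. Since $n$ is maximal,
$1/\Pi_n\le C(d_0+A+\rho)$, and the assertion follows.
\end{proof}

The same lemma holds for $X^s$. Mollifying at scale $\rho$ gives $C^1$
fields $\widehat X^u,\widehat X^s$ with
\begin{equation}\label{hat}
|\widehat X^u-X^u|\le\rho,\qquad |\widehat X^u-U|\le Ch^2,\qquad
\|\widehat X^u-U\|_{C^1}\le Ch^{1/2},
\end{equation}
and likewise for $\widehat X^s$. Thus a word defines a homeomorphism
$\Psi$, by the flows of $X^u$ and $X^s$, and a $C^1$ diffeomorphism
$\widehat\Psi$, by the flows of the mollified fields. For bounded words,
Gronwall's inequality shows that $\Psi$ and $\widehat\Psi$ differ by
$O(\rho)$. Also, as $h\to0$, the map $\widehat\Psi$ converges in $C^1$ to
the corresponding horocyclic map, jointly in the point and the times.

\subsection{Accessibility for almost every embedding}

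Call a parameter {\bfi $\delta$-accessible} if each point of the band is
the center of a ball of radius $c\delta$ in which any point is taken to
any other by some $\widehat\Psi$ with a bounded word. The constant $c$ and
the bound on the word depend only on $N$.

\begin{prop}\label{access}
There is $C_1$ such that, for $\delta=e^{-C_1/h}$, $R\ge C_1$ and small
$h$, all parameters in the retained boxes are $\delta$-accessible, apart
from a set of measure at most $e^{-1/h}$.
\end{prop}

\begin{proof}
\emph{Step 1: a criterion.} Start at $(w_-,v)$ and follow the words of
Lemma \ref{paths}(b) with the mollified fields. By the implicit function
theorem, we can adjust three times in each half by $O(h^2)$, so that the
path passes over $w$ and ends over $w'$. Let $\Delta(w,w',v)$ be its final
height. This function is continuous in all variables and in $a$, and it is
$2$-Lipschitz in $(w',v)$. Put $\Delta_i(v)=\Delta(w_i,w_+,v)$.

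Suppose that
\begin{equation}\label{crit}
\max_{l=1,2}|\Delta_l(v)-\Delta_0(v)|>\delta\quad\text{for every }v .
\end{equation}
As $w$ ranges over $O$ and $w'$ over a ball of radius $\delta/8$, the
intermediate value theorem shows that the endpoints fill a ball of radius
$\delta/8$. By Lemma \ref{paths}(a), any point $z$ of the band is joined
to some $(w_-,v)$, and hence to the center of such a ball. Pull the ball
back by this bounded word, which acts by a bi-Lipschitz map. We obtain a
ball about $z$ whose points are all joined to $z$. So (\ref{crit}) implies
$\delta$-accessibility.

\emph{Step 2: two perturbations.} Let $L$ be a large constant and
$D=\lceil L/h\rceil$. For $l=1,2$, put $y=\iota_0(q)-\iota_0(x_l)$. Choose
a coordinate $y_j$ whose derivative in the direction $w_l$ is largest in
absolute value, and set
$$
\psi_l(q)=D\sin y_j\,\prod_{i=1}^d
\Bigl(\frac{\sin(Dy_i/2)}{D\sin(y_i/2)}\Bigr)^{8}.
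$$
Then $|\nabla^k\psi_l|\le C_kD^k(1+D\dist(q,x_l))^{-7}$. Let $n_l$ be the
unit vector along $\II(w_l,w_l)$. The function $\psi_l$ is a trigonometric
polynomial in $\iota_0$ of degree at most $4D$ in each variable. Taking
$L'$ large compared with $L$, we see that adding $\psi_ln_l$ to the
embedding means adding to $a$ a vector $\xi_l$ supported in
$|\nu|\le L'/h$, with $\|\xi_l\|_\infty\le e^{C/h}$.

Let $\mu\beta_l$ be the derivative of $v\circ\Phi_h$ in the direction
$\xi_l$. Differentiating (\ref{shake}) with $q_{k-1}$ and $q_k$ fixed
gives
$$
d\iota(q_k)^Td\iota(q_{k+1})\,\dot q_{k+1}
=-\bigl(n_l\cdot\delta^2\iota\bigr)\,d\psi_l(q_k)
-\bigl(\delta^2\psi_l\bigr)\,d\iota(q_k)^Tn_l ,
$$
where $\delta^2$ denotes the second difference in $k$. Here
$\delta^2\iota=h^2\II(p,p)+O(h^3)$ and
$d\iota(q_k)^Tn_l=O(h+\dist(q_k,x_l))$. Moreover,
$$
\beta_l=\frac{\langle p,\dot q_{k+1}\rangle}{h|p|^2}+O(|\dot q_{k+1}|).
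$$
With $\varpi_l=(1+\dist(q,x_l)/h)^{-4}$, we obtain
\begin{equation}\label{beta}
\begin{gathered}
|\beta_l|\ge cL-C\ \text{ over }w_l,\qquad
|\nabla\beta_l|\le CL^2h^{-1}\varpi_l,\\
|\beta_l|\le C\varpi_l\ \text{ where }\dist(q,x_l)\ge h/8\Lambda .
\end{gathered}
\end{equation}
The constants in (\ref{beta}) do not depend on $L$, $R$ or $\eta$.

\emph{Step 3: the path functional.} Given a function $\phi$ and an
$su$-path, define $\mathcal S(\phi)$ by adding, over the legs from $z$ to
$z'$, the sums
$$
\sum_{k\ge0}\bigl(\phi(\Phi_h^kz)-\phi(\Phi_h^kz')\bigr)
\quad\text{or}\quad
\sum_{k\ge1}\bigl(\phi(\Phi_h^{-k}z')-\phi(\Phi_h^{-k}z)\bigr),
$$
according as the leg is stable or unstable. By telescoping, the change of
height along the path is $\mathcal S(v\circ\Phi_h-v)$. We cut off all
functions outside the larger band. This causes an error less than $\rho$,
since orbits need exponentially many steps to get there.

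Let $\mathcal S_i$ be the functional of the true $su$-path which has the
initial point and the times that define $\Delta_i(v)$. We claim that, for
large $L$ and as $h\to0$,
\begin{equation}\label{diag}
|\mathcal S_l(\beta_l)|\ge1,\qquad
\mathcal S_i(\beta_l)=o(1)\quad(i\ne l).
\end{equation}
Split each sum at the time when its leg has contracted by a factor of
about $h^{3/2}$. This time is $O(\log(1/h))$.

Consider first the later terms. In each unit of time the sum of $\varpi_l$
along an orbit is bounded, since the orbit follows a geodesic with steps
comparable to $h$. The legs continue to contract exponentially. By the
gradient bound in (\ref{beta}), the later terms add up to $O(L^2h^{1/2})$.

Now consider the earlier terms. The corners are $O(h^2)$-close to those of
Lemma \ref{paths}. Expansion and contraction factors are reciprocal, so
(\ref{sep}) shows that their orbits stay $O(h^{1/2})$-close to the
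corresponding geodesics. By (\ref{avoid}), they stay at distance at least
$c/\log^2(1/h)$ from $x_l$, and they contribute $o(1)$. The only exception
is the orbit of the corner over $w_l$, at times $|t|\le t_0$. Its term
with $k=0$ occurs once and has size at least $cL-C$. Its other terms lie
at distances comparable to $|k|h$ from $x_l$, and they add up to at most
$C$. This proves (\ref{diag}), and we now fix $L$.

\emph{Step 4: comparison of two parameters.} Let $a'$ and
$a''=a'+A_1\xi_1+A_2\xi_2$ lie in one box, with
$|A|=\max|A_l|\le\mu^{-1}$. Mark the associated objects by primes, and put
$e=v\circ\Phi'_h-v$. Then
$$
\Delta_i''-\Delta_i'=\bigl(\mathcal S_i''(e)-\mathcal S_i'(e)\bigr)
+\mu\sum_lA_l\,\mathcal S_i''(\beta_l)+O(h^{-C}\mu|A|^2+\rho).
$$
To estimate the first bracket, add a second vertical variable $\bar v$.
Extend \emph{both} maps by the same rule $\bar v\mapsto\bar v+\mu e(z)$. By
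(\ref{esmall}), the $m$th powers of the two extensions satisfy the
hypotheses of Lemma \ref{lip}, and their $C^1$ distance is at most
$h^{-C}\mu|A|$. Their invariant fields therefore differ by
$O(h^{-C}\mu|A|+\rho)$. By (\ref{hat}), Gronwall's inequality and the
regularity of the words, the same bound holds for the adjusted times and
for the lifted paths.

The changes of $\bar v$ along the lifted paths are $\mu\mathcal S_i'(e)$
and $\mu\mathcal S_i''(e)$. So the bracket is $O(h^{-C}|A|+\rho)$, and its
first term is negligible in comparison with $\mu|A|$. With (\ref{diag}),
this gives
\begin{equation}\label{trans}
\max_{l=1,2}\bigl|(\Delta_l''-\Delta_0'')-(\Delta_l'-\Delta_0')\bigr|
\ge\tfrac12\mu|A|-C\rho .
\end{equation}

\emph{Step 5: the measure estimate.} Fix the coordinates with
$|\nu|>L'/h$. What remains of a box is a cube of side
$\zeta\approx e^{-7c_0/h}$ and dimension $n\le h^{-C}$. For fixed $v$, let
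$Z_v$ be the closed subset of this cube on which
$|\Delta_l(v)-\Delta_0(v)|\le5\delta$ for $l=1,2$. Translate $Z_v$ by the
vectors $A_1\xi_1+A_2\xi_2$ with
$$
A\in\delta\mathbb Z^2,\qquad
|A|\le\frac{\zeta}{2n\,(1+\max_l\|\xi_l\|_\infty)} .
$$
By (\ref{trans}) these translates are disjoint. They lie in a cube of side
$\zeta(1+2/n)$. Hence $Z_v$ has relative volume at most
$e^{C_2/h}\delta^2$, where $C_2$ does not depend on $\delta$, $R$ or
$\eta$.

If (\ref{crit}) fails, then the parameter lies in $Z_v$ for some $v$ in a
fixed net with $O(\mu/\delta)$ points. This has probability at most
$C\mu e^{C_2/h}\delta$. It suffices to take $C_1=C_2+c_0+2$.
\end{proof}

\subsection{A quantitative Hopf argument}

In this subsection the parameter is $\delta$-accessible, and $u$ is a
measurable function on the closed manifold with
\begin{equation}\label{almost}
0\le u\le1,\qquad \|u\circ F-u\|_{L^1}\le\rho .
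\end{equation}
Integrals are taken with respect to the invariant volume, and $u_A$
denotes the average of $u$ over $A$.

\begin{lemma}\label{weak}
Let $\Psi_t$ be the flow of $X^u$ or $X^s$, with $t$ bounded. For every
Lipschitz function $\chi$,
$$
\Bigl|\int\chi\,(u-u\circ\Psi_t)\Bigr|\le C\|\chi\|_{\rm Lip}\,\rho^{1/3},
$$
where the norm, which includes the supremum, is taken in the unmagnified
metric.
\end{lemma}

\begin{proof}
Consider $X^u$, and let $\|\chi\|_{\rm Lip}=1$. The function
$\psi=\chi-(\chi/\Jac\Psi_t)\circ\Psi_{-t}$ satisfies
$\int\psi g=\int\chi\,(g-g\circ\Psi_t)$ for every bounded $g$. By
(\ref{jac}), it is bounded and H\"older along unstable leaves. Taking
$g=\psi\circ F^{-j}$ gives
$$
\Bigl|\int\psi\cdot\psi\circ F^{-j}\Bigr|\le C\theta^j,\qquad\theta<1,
$$
because $F^{-j}$ contracts the arc from $z$ to $\Psi_tz$. Therefore
$n^{-1}\sum_{j<n}\psi\circ F^{-j}$ has $L^2$ norm at most $Cn^{-1/2}$. On
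the other hand, (\ref{almost}) gives
$\int u\cdot\psi\circ F^{-j}=\int u\psi+O(j\rho)$. Hence
$|\int u\psi|\le C(n^{-1/2}+n\rho)$. Take $n\approx\rho^{-2/3}$. For $X^s$,
replace $F$ by $F^{-1}$.
\end{proof}

Put $r=\rho^{1/100}$, and assume that $R$ is so large that
$r\le\min(\mu^{-1},\delta^2)$. Cubes are taken in a fixed finite atlas of
$S$, together with the coordinate $v$.

\begin{lemma}\label{transport}
There is $\gamma\in(0,1]$ such that $|u_A-u_{\widehat\Psi A}|\le Cr^\gamma$
for every bounded word and every cube $A$ in the band with side between
$r^2$ and $r$.
\end{lemma}

\begin{proof}
It suffices to treat one leg, applied to a bi-Lipschitz image $A'$ of such
a cube. The invariant volume of $A'$ is at least $cr^8/\mu\ge cr^9$.
Smoothing its indicator function at scale $r^3$ causes a relative error
$O(r)$. It gives a function of unmagnified Lipschitz norm $O(r^{-4})$. By
Lemma \ref{weak},
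$$
|u_{A'}-(u\circ\Psi_t)_{A'}|\le Cr+Cr^{-13}\rho^{1/3}\le Cr .
$$

Next, $\log\Jac\Psi_t$ varies by $O(r^\gamma)$ on $A'$. Indeed, by Lemma
\ref{lip} the function $\log J$ is Lipschitz on the band up to an error
$O(\rho)$. So the logarithm of the $j$th factor in (\ref{jac}) varies on
$A'$ by at most $Cb^jr$, where $b$ bounds $\|DF^{-1}\|$ on the band. For
$j\le h^{-2}$ its absolute value is at most $C(2^{-j}+\rho)$, and the later
factors are negligible by (P1). Splitting the product where
$b^j\approx r^{-1/2}$ gives an exponent $\gamma$ depending only on $b$.
Thus $(u\circ\Psi_t)_{A'}=u_{\Psi_tA'}+O(r^\gamma)$.

Finally, $\Psi_tA'$ and $\widehat\Psi_tA'$ differ only within distance
$O(\rho)$ of the boundary of the latter set.
\end{proof}

\begin{prop}\label{poincare}
There is $\kappa>0$ with the following property. If $u$ satisfies
{\rm(\ref{almost})} and vanishes where $\Lambda<|p|\le2\Lambda$, then its
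integral over the band is at most $C\mu\delta^{-2}r^\kappa$.
\end{prop}

\begin{proof}
Consider a dyadic grid whose cubes of level $j$ have side $2^jr^2$, for
$0\le j\le n=\lfloor\log_2(1/r)\rfloor$. Let $Q_*$ be a cube of side
comparable to $\delta$, made up of cubes of level $n$, in which any two
points are joined by a bounded word. Let $I_j$ be the smallest interval
containing the averages of $u$ over the cubes of level $j$ in $Q_*$. These
intervals are nested and decreasing. Let $o_j\le1$ be their lengths.

Take two cubes $Q,Q'\subset Q_*$ of level $j$, and a map $\widehat\Psi$
taking the center of $Q$ to that of $Q'$. Let $A\subset Q$ be a concentric
cube, smaller by a fixed power of two, such that
$A'=\widehat\Psi A\subset Q'$. The sets $A$ and $A'$ fill fractions
$\vartheta,\vartheta'\ge c$ of $Q$ and $Q'$.

Let $k$ be a large fixed integer and $j\ge k$. Both $A$ and $Q\setminus A$
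are unions of cubes of level $j-k$. So $u_A\in I_{j-k}$, and
$$
u_Q\le\vartheta\,u_A+(1-\vartheta)\max I_{j-k}.
$$
Decompose $Q'\setminus A'$ into maximal grid cubes of level at most $j-k$.
Those of level $i<j-k$ lie within $C2^ir^2$ of the boundary of $A'$, so
they fill a fraction at most $C2^{i-j}$ of $Q'$. Their averages are within
$o_i$ of $I_{j-k}$. The fraction left uncovered is at most $C2^{-j}$. By
Lemma \ref{transport},
$$
u_{Q'}\ge\vartheta'u_A+(1-\vartheta')\min I_{j-k}
-C\sum_{i<j-k}2^{i-j}o_i-C2^{-j}-C'r^\gamma .
$$
Subtracting, and using $u_A\in I_{j-k}$, we find
\begin{equation}\label{osc}
o_j\le(1-c)\,o_{j-k}+C\sum_{i<j-k}2^{i-j}o_i+C2^{-j}+C'r^\gamma .
\end{equation}
Here $c$ and $C$ are determined by the bi-Lipschitz bounds for the
horocyclic maps, so they do not depend on $R$ or $\eta$. Choose $k$ large,
and then $\kappa\le\min(\gamma,\frac12)$ small, so that
$$
(1-c)2^{\kappa k}+C\sum_{i>k}2^{-i/2}\le1-c/2 .
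$$
Induction in (\ref{osc}) gives $o_j\le C''2^{-\kappa j}$. In particular
$o_n\le Cr^\kappa$.

A ball in $Q_*$ of radius comparable to $\delta$ is a union of cubes of
level $n$, up to a fraction $O(r/\delta)$. So the averages of $u$ over two
neighboring balls of radius $c'\delta$ differ by $O(r^\kappa/\delta)$. Any
such ball in the band is linked to a ball on which $u=0$ by a chain of
$O(\mu/\delta)$ neighbors. All these averages are therefore
$O(\mu\delta^{-2}r^\kappa)$, and the assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}

Choose $R$ so large that the bound in Proposition \ref{poincare} is at
most $e^{-3/h}$ for small $h$. Next we choose $\eta$. The map $\Phi_h$ at
speed $\eta$ is conjugate to $\Phi_{\eta h}$ at speed one. So (\ref{bea})
provides a function $0\le\chi\le1$, equal to $0$ for $|p|\le\eta$ and to
$1$ for $|p|\ge2\eta$, with
$$
|\chi\circ\Phi_h-\chi|\le e^{-c/(\eta h)},
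$$
where $c$ does not depend on $\eta$. Take $\eta<1/(16\Lambda)$ so small
that the right side is at most $\rho^2$.

By Proposition \ref{access} and the Borel--Cantelli lemma, almost every
$a\in\mathcal A_N$ is $\delta$-accessible for all small $h$ of the form
$2^{-i}$. Discard the exceptional null sets for all integers $N$ and
$\Lambda$, and fix one of the remaining parameters.
\medskip

\noindent {\bf The Time of Escape.} Let $h=2^{-i}$ be small. Let
$n(z)\in[0,\infty]$ be the first step at which the numerical trajectory of
$z$ has $|p|>\Lambda$. Put
$$
u=\chi\cdot\min(1,\rho^2n),
$$
extended by zero to the closed manifold. Where $u>0$ we have
$n\circ\Phi_h=n-1$. Hence $u\circ\Phi_h-u\ge-2\rho^2$ everywhere. This
difference has integral zero, so its $L^1$ norm is $O(\rho^2)$, and
(\ref{almost}) holds.

By Proposition \ref{poincare}, the points of the band with
$n\ge e^{2R/h}$ have volume at most $e^{-3/h}$. An arbitrary small step is
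reduced to a dyadic one by rescaling $p$ by a factor between $\frac12$ and
$1$. Applying the estimate with an integer larger than $2\Lambda$ in place
of $\Lambda$ proves (ii).
\medskip

\noindent {\bf Almost Sure Growth.} By scaling, it suffices to prove (i)
for $h=1$. Use the coordinates $(w,\ell)$, where $\ell=\log|p|$. Let $s_0$
be small. Near a point of speed $s\le2s_0$, a block of $\lceil T/s\rceil$
steps is uniformly $C^2$-close to a map
$(w,\ell)\mapsto(g_{\tau(\ell)}w,\ell)$, where $\tau$ and its derivatives
are comparable to $T$. For large $T$, these blocks preserve and expand a
fixed cone about $U$, and their inverses do the same for $V$. Curves
tangent to the cones keep bounded curvature and are expanded with bounded
distortion, as long as they remain in $|p|\le2s_0$.

Suppose that (i) fails. The region $0<|p|\le s_0$ has finite volume, so
the points whose full orbits stay in it form a set of positive measure.
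Let $K$ be the support, in $p\neq0$, of the restriction of volume to this
set. Iterating the cones defines continuous invariant line fields $E^u$
and $E^s$ on $K$.

Almost every $z\in K$ is recurrent. By Fubini's theorem, almost every
$z\in K$ is also a density point of $K$ on some smooth curve tangent to
the unstable cone. At the return times of $z$, take arcs of a fixed small
length, centered at the iterates of $z$, in the images of this curve. By
bounded distortion, the proportion of these arcs lying in $K$ tends to
one. A limit of the arcs is thus an arc of the same length, centered at
$z$, contained in $K$ and tangent to $E^u$. Taking limits once more gives
such an arc at every point of $K$. The same holds for $E^s$. Consequently
every bounded word can be followed inside $K$ along these line fields.

Let $z_*$ be a point of $K$ of maximal speed $s_*\le s_0$. Choose
$h=2^{-i}$ with $1\le s_*/h<2$, and rescale so that $z_*$ lies in the band
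for $\Lambda=2$. If $s_0$ was chosen small enough, the parameter is
$\delta$-accessible for this $h$. Orbits of the true map and of the
closed-up map starting in the band agree for more than $h^{-2}$ blocks in
both directions. So the line fields on $K$ differ there from those of
Section \ref{fields} by less than $\rho$.

Some bounded word takes $z_*$, under the mollified fields, to the point at
distance $c\delta/2$ vertically above it. By (\ref{hat}) and Gronwall's
inequality, following the same word inside $K$ leads to within $O(\rho)$
of that point. Since $\rho$ is much smaller than $\delta/\mu$, we reach a
point of $K$ whose speed exceeds that of $z_*$. This contradiction proves
(i). \qed
\medskip

\noindent {\bf More General Systems.} Both theorems require uniform
hyperbolicity of the energy levels. Some such hypothesis is necessary,
since KAM tori confine sets of positive measure. Theorem \ref{growth} uses
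two degrees of freedom through the regularity of $U$ and $V$ and the
reciprocity of their rates, and it holds only for almost every embedding.
We do not know whether any surface with Anosov geodesic flow admits an
embedding for which SHAKE has an invariant hypersurface as in Theorem
\ref{rigid}(b).

\end{document}
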